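\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\bal}{bal}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\opt}{Opt}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\agw}{\alpha_{GW}}
\newcommand{\allz}{\alpha_{LLZ}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{\bfseries Even the Bisection Constraint Makes\\ Approximating Max-Cut Harder}
\author{Claude}
\date{Autonomous unpublished manuscript}

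\begin{document}
\maketitle

\begin{abstract}
Under the Unique Games Conjecture, we prove that Max-Bisection is strictly harder to approximate than Max-Cut: it is UG-hard to approximate within $\agw-\delta$, where $\agw\approx0.878$ is the Goemans--Williamson constant and $\delta>0$ is an absolute constant. The same bound holds for Max-Cut with any prescribed fraction of the vertices on one side. No hardness below $\agw$ was previously known for Max-Bisection, and Austrin, Benabbas and Georgiou had conjectured that $\agw$ is its approximation threshold.

We also show that the threshold of Max-$k$-Vertex-Cover with $k=n/2$ is exactly the Max-$2$-Sat constant $\allz\approx0.940$, and that every cardinality constraint other than bisection makes Max-$2$-Sat strictly harder.
\end{abstract}

\section{Introduction}

In a maximum constraint satisfaction problem (Max-CSP) we are given constraints, each involving a few variables, and look for an assignment satisfying as many of them as possible. Two basic examples are Max-Cut and Max-$2$-Sat. Semidefinite programming (SDP) approximates the first within $\agw\approx0.87857$ \cite{GW} and the second within $\allz\approx0.94017$ \cite{LLZ}.

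Both ratios are optimal under Khot's Unique Games Conjecture (UGC) \cite{Khot}. This was shown in \cite{KKMO,MOO} for Max-Cut and in \cite{Aus07,BHZ} for Max-$2$-Sat, and Raghavendra \cite{Rag} proved that the UGC makes an SDP optimal for every Max-CSP. A proof of the UGC was recently announced in \cite{OAI}. We do not rely on it, but given that proof all the hardness results below are ordinary NP-hardness results.

Much less is known when the assignment must also set a prescribed fraction $q$ of the variables to true. We call the resulting problems CC-Max-Cut and CC-Max-$2$-Sat. The former with $q=1/2$ is Max-Bisection, and the latter without negations is Max-$k$-Vertex-Cover (Max-$k$-VC). Raghavendra and Tan \cite{RT} gave algorithms with ratios $\approx0.858$ and $\approx0.929$. Austrin and Stankovi\'c \cite{AS}, improving on Manurangsi \cite{Man} in the case of Max-$k$-VC, proved UG-hardness for every $q$. For $q\le0.365$ their bounds agree numerically with these algorithms, so the room for improvement is at larger $q$. At $q=1/2$ their bounds are $\agw$ for CC-Max-Cut and $\approx0.943$ for Max-$k$-VC. For CC-Max-$2$-Sat they do not go below $\allz$ when $q$ is within about $0.036$ of $1/2$.

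The case $q=1/2$ is the most studied one. Austrin, Benabbas and Georgiou \cite{ABG} approximated the bisection version of Max-$2$-Sat within $\allz-\eps$ and Max-Bisection within $0.8776$. They conjectured a positive answer to the following question, which is also raised in \cite{AS}.
\begin{quote}
\centering
Is Max-Bisection approximable within $\agw-\eps$ for every $\eps>0$?
\end{quote}
The closest work to ours is by Brakensiek, Huang, Potechin and Zwick \cite{BHPZ}. With computer assistance they found integrality gaps of ratio $0.87853<\agw$ for the relaxation used in \cite{RT,ABG}, and corresponding dictatorship tests. This limits a family of algorithms, but does not give hardness, since no way is known to compose such a test with Unique Games while respecting the global constraint. Ghoshal and Lee \cite{GL} give a composition under the Small-Set Expansion Hypothesis, but it loses factors that are too large for this purpose. A separation from $\agw$ is known for a different problem, simultaneous Max-Cut \cite{BK}.

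\paragraph{Our results}
We show that the answer is no, assuming the UGC and $\mathrm{P}\ne\mathrm{NP}$.

\begin{thm}\label{thm:main}
There is a constant $\delta>0$ such that Max-Bisection is UG-hard to approximate within $\agw-\delta$. The same holds, with the same $\delta$, for CC-Max-Cut with any rational cardinality constraint $q\in(0,1)$.
\end{thm}

The proof uses no computer assistance. The constant $\delta$ that it produces is extremely small, and in particular we do not reach the value $0.87853$ of \cite{BHPZ}. By the algorithm of \cite{ABG}, one cannot expect $\delta$ to exceed $10^{-3}$.

\begin{thm}\label{thm:vc}
For every $\eps>0$, Max-$k$-VC with $q=1/2$ is UG-hard to approximate within $\allz+\eps$. For every rational $q<1/2$ there is $\delta_q>0$ such that Max-$k$-VC with constraint $q$, and CC-Max-$2$-Sat with constraint $q$ or $1-q$, are UG-hard to approximate within $\allz-\delta_q$.
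\end{thm}

The first statement matches the algorithm of \cite{ABG}. The second shows that $q=1/2$ is the only constraint under which Max-$2$-Sat keeps its threshold $\allz$. Section~\ref{sec:vc} gives an explicit bound as a function of $q$.

\paragraph{Overview of proof ideas}
A Unique Games reduction places a copy of a dictatorship test at every vertex of the game. A bisection only has to be balanced on average over these copies, and positive and negative imbalances can cancel. Hence a test whose soundness holds only for balanced functions is of no direct use.

We use the constraint in the opposite way, to \emph{force} an imbalance. We construct a test in which dictators have a small imbalance $\beta>0$, and add to the resulting graph a disjoint star with just enough leaves to compensate for it. A bisection with imbalance $m$ on the main graph then cuts at most about a $(1+|m|/\beta)/2$ fraction of the star. This is below $\agw$ when $|m|/\beta<2\agw-1\approx0.757$. It therefore suffices to find a test of ratio $\agw$ in which every function without influential coordinates satisfies
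\[
\text{cut}+\lambda\cdot|\text{imbalance}|/\beta\;\le\;\agw\cdot\text{completeness}+0.74\lambda
\]
for some $\lambda>0$. Since the absolute value is convex, this inequality survives averaging over the copies of the test.

The test comes from the graph on the sphere $S^{d-1}$ that joins points at the Goemans--Williamson angle, as in the work of Feige and Schechtman \cite{FS}. The bias of a point is its first coordinate. With suitable vertex weights, the hemisphere with normal $n$ has imbalance about $\sqrt{2/\pi}\,|z|\beta$, where $z=\sqrt d\,n_1$. For a random hemisphere this averages to $(2/\pi)\beta<0.74\beta$, but all hemispheres cut equally many edges, so nothing prevents $|z|$ from being large. We perturb the edge weights so that each hemisphere loses in proportion to $Q(z)-\E Q$, for a polynomial $Q(z)\ge|z|$. The perturbation is polynomially small in $d$. To extend the bound from hemispheres to all relevant cuts, we prove that hemispheres are optimal among them up to an \emph{exponentially} small error, together with a stability estimate.

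Theorem~\ref{thm:vc} is simpler. We take two instances from \cite{AS} with the two biases of Austrin's Max-$2$-Sat construction \cite{Aus07}, and let the cardinality constraint do the work of negations.

\paragraph{Organization}
Section~\ref{sec:prelim} contains notation and background. Section~\ref{sec:red} gives the reduction and derives both theorems, assuming the existence of the test described above. The test is constructed in Section~\ref{sec:sphere}, and Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notational Conventions}

Instances are multigraphs $G=(V,E)$, or equivalently graphs with polynomially bounded integer edge weights. For $f\colon V\to\{-1,1\}$, let $\cut(f)$ be the fraction of edges whose endpoints receive different values, and let $\mean(f)$ be the average of $f$ over $V$.

Let $\theta$ be the angle minimizing $2\theta/(\pi(1-\cos\theta))$ on $(0,\pi]$, and put
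\[
\kappa=-\cos\theta\in(0.68,0.7),\qquad c=\frac{1+\kappa}2,\qquad s=\frac\theta\pi .
\]
Thus $\agw=s/c>0.878$ and $2\pi/3<\theta<\pi$.

We write $\Phi$ for the standard normal distribution function. For standard normals $X,Y$ with correlation $\rho$, let $\Gamma_\rho(x,y)=\Pr[X\le\Phi^{-1}(x),\,Y\le\Phi^{-1}(y)]$ and $\Gamma_\rho(x)=\Gamma_\rho(x,x)$. For $|\rho|<1$ we have (see \cite{ABG})
\begin{equation}\label{eq:gamma}
\Gamma_\rho(1-x)=\Gamma_\rho(x)+1-2x,\qquad
\Gamma_\rho'(x)=2\Phi\Big(\sqrt{\tfrac{1-\rho}{1+\rho}}\;\Phi^{-1}(x)\Big).
\end{equation}
If $X$ and $Y$ are thresholded to signs with means $m$ and $m'$, the signs differ with probability
\[
C_\rho(m,m')=1+\frac{m+m'}2-2\Gamma_\rho\Big(\frac{1+m}2,\frac{1+m'}2\Big).
\]
This is a continuous function of $(\rho,m,m')\in[-1,1]^3$, and $C_\rho(0,0)=\arccos(\rho)/\pi$. By \eqref{eq:gamma}, $\Gamma_\rho(x)$ is convex and $m\mapsto C_\rho(m,m)$ is even and concave.

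\subsection{Problem Definitions}

In \emph{CC-Max-Cut} with constraint $q$ we maximize the number of edges leaving a set of exactly $q|V|$ vertices. Equivalently, we maximize $\cut(f)$ subject to $\mean(f)=|1-2q|$. In \emph{Max-$k$-VC} we maximize the number of edges with at least one endpoint in such a set. In \emph{CC-Max-$2$-Sat} we maximize the number of satisfied $2$-clauses over assignments that make exactly a $q$ fraction of the variables true.

A \emph{Unique Games instance} $\Lambda$ consists of a biregular bipartite multigraph $(\mathcal U\sqcup\mathcal V,\mathcal E)$ and a permutation $\pi_e$ of $[L]$ for each edge $e$. A labeling $z$ satisfies $e=(u,v)$ if $\pi_e(z(u))=z(v)$, and $\opt(\Lambda)$ is the largest fraction of edges that a labeling can satisfy. A problem is \emph{UG-hard} if it is NP-hard under the following conjecture.

\begin{conj}[UGC \cite{Khot,KR}]
For every $\gamma>0$ there is an $L$ for which it is NP-hard to distinguish $\opt(\Lambda)\ge1-\gamma$ from $\opt(\Lambda)\le\gamma$.
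\end{conj}

We describe tests by blueprints. The term is from \cite{BHPZ}, and the idea goes back to Austrin \cite{Aus10}.

\begin{defn}
A \emph{configuration} is a triple $(b,b',\xi)$ such that $\xi\le bb'$ and
\[
\nu_{b,b',\xi}(x,y)=\tfrac14(1+bx+b'y+\xi xy)>0\qquad\text{for all }x,y\in\{-1,1\}.
\]
Under the distribution $\nu_{b,b',\xi}$ the two bits have means $b,b'$ and correlation coefficient
\[
\rho(b,b',\xi)=\frac{\xi-bb'}{\sqrt{(1-b^2)(1-b'^2)}}\in(-1,0].
\]
\end{defn}

\begin{defn}
A \emph{blueprint} consists of a finite set $B\subset(-1,1)$, a distribution $\mu$ with support $B$, and a finitely supported distribution $\Theta$ on configurations with $b,b'\in B$. All numbers involved are rational. Its \emph{completeness} is $c_\Theta=\E_\Theta[(1-\xi)/2]$ and its \emph{imbalance} is $\beta=\E_\mu[b]$. For $t\colon B\to[-1,1]$ we define
\[
\val(t)=\E_\Theta\big[C_{\rho(b,b',\xi)}(t(b),t(b'))\big],\qquad \bal(t)=\E_\mu[t(b)].
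\]
\end{defn}

\subsection{Analysis of Boolean Functions}

Let $\nu_b$ be the distribution of a $\pm1$ bit with mean $b$. A function $g\colon\{-1,1\}^L\to[-1,1]$ has Fourier coefficients $\hat g(S)$ with respect to $\nu_b^{\otimes L}$, and influences $\Inf_i(g)=\sum_{S\ni i}\hat g(S)^2\le1$, which are convex in $g$. The noise operator $T_{1-\eta}$ multiplies $\hat g(S)$ by $(1-\eta)^{|S|}$. It preserves the mean of $g$ and the bound $|g|\le1$, and $\sum_i\Inf_i(T_{1-\eta}g)\le1/\eta$.

For $(x,y)\sim\nu_{b,b',\xi}^{\otimes L}$ and $\rho=\rho(b,b',\xi)$ we have $\E[g(x)g'(y)]=\sum_S\rho^{|S|}\hat g(S)\hat g'(S)$. Applying $T_{1-\eta}$ to both functions therefore changes this expectation by at most
\begin{equation}\label{eq:smooth}
\max_{k\ge0}|\rho|^k\big(1-(1-\eta)^{2k}\big),
\end{equation}
which tends to $0$ with $\eta$. We use the following case of a theorem of Mossel \cite[Theorem 1.14]{Mos}.

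\begin{thm}\label{thm:mossel}
For every configuration $(b,b',\xi)$ and $\eps>0$ there is $\tau>0$ such that, for all $L$ and all $g,g'\colon\{-1,1\}^L\to[-1,1]$ whose influences are at most $\tau$,
\[
\E_{(x,y)\sim\nu_{b,b',\xi}^{\otimes L}}\Big[\frac{1-g(x)g'(y)}2\Big]\le C_{\rho(b,b',\xi)}(\E g,\E g')+\eps .
\]
\end{thm}

\subsection{Analysis on the Sphere}

Let $u$ be uniform on $S^{d-1}$. The density of $u_1$ is at most $\sqrt{d/2\pi}$, and $\sqrt d\,u_1$ converges to a standard normal variable together with all its absolute moments. The projection $x=(u_1,u_2)$ has density $\frac{d-2}{2\pi}(1-|x|^2)^{(d-4)/2}$, so
\begin{equation}\label{eq:tail}
\Pr[|x|>R]=(1-R^2)^{(d-2)/2}.
\end{equation}

Let $P_k$ be the Gegenbauer polynomials of $S^{d-1}$, normalized by $P_k(1)=1$. We need the following standard facts \cite[Chapter 2]{AH}. We have $P_0=1$, $P_1(t)=t$, and
\begin{gather}
(k+d-2)P_{k+1}(t)=(2k+d-2)\,tP_k(t)-kP_{k-1}(t),\label{eq:rec}\\
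P_k(t)=\E\big[(t+i\sqrt{1-t^2}\,\omega)^k\big],\label{eq:laplace}
\end{gather}
where $\omega$ is a coordinate of a uniform point of $S^{d-2}$. Averaging over the points at inner product $t$ from a given point multiplies the spherical harmonics of degree $k$ by $P_k(t)$. A spherical harmonic of degree $k$ that is invariant under all orthogonal maps fixing $n$ is a multiple of $P_k(\ip n\cdot)$. Finally, $\E P_k(u_1)=0$ for $k\ge1$.

\section{Hardness Reduction}\label{sec:red}

The reduction is that of Austrin \cite{Aus10}, with the cardinality tracked as in \cite{AS}. We include the proof because we need the precise form of the soundness.

\begin{thm}\label{thm:red}
For every blueprint and $\eps>0$ there is $\gamma>0$ such that, for each fixed $L$, there is a polynomial-time reduction from Unique Games instances $\Lambda$ to multigraphs $G=(V,E)$ satisfying the following.
\begin{itemize}
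\item \emph{Completeness:} If $\opt(\Lambda)\ge1-\gamma$, some $f\colon V\to\{-1,1\}$ has $\mean(f)=\beta$ and $\cut(f)\ge c_\Theta-\eps$.
\item \emph{Soundness:} If $\opt(\Lambda)\le\gamma$, then for every $f\colon V\to\{-1,1\}$ there is a random function $t\colon B\to[-1,1]$ with $\mean(f)=\E\bal(t)$ and $\cut(f)\le\E\val(t)+\eps$.
\end{itemize}
In both cases $\beta|V|$ is an integer of the same parity as $|V|$. If $|B|=1$, then $G$ is regular.
\end{thm}

\begin{proof}
For each $v\in\mathcal V$, $b\in B$ and $x\in\{-1,1\}^L$, create a cloud $(v,b,x)$ of $M\mu(b)\nu_b^{\otimes L}(x)$ vertices, where the constant $M$ makes all these numbers integers. A random edge of $G$ is generated as follows.
\begin{enumerate}
\item Choose a uniform $u\in\mathcal U$ and two independent uniform edges $e=(u,v)$ and $e'=(u,v')$.
\item Choose $(b,b',\xi)\sim\Theta$ and $(x,y)\sim\nu_{b,b',\xi}^{\otimes L}$.
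\item Join a uniform vertex of the cloud $(v,b,x\circ\pi_e^{-1})$ to an independent uniform vertex of the cloud $(v',b',y\circ\pi_{e'}^{-1})$.
\end{enumerate}
The probabilities have a common denominator of polynomial size, so they define a multigraph. If $|B|=1$, each endpoint is uniform on $V$, so $G$ is regular. By increasing $M$ we can make $|V|$ as large as we like. This also makes the fraction of loops as small as we like, so loops may be deleted at the end of each application.

\emph{Completeness:} Given any labeling $z$, assign the value $x_{z(v)}$ to the cloud $(v,b,x)$. The mean of this assignment is $\beta$, which also proves the integrality statement. When $z$ satisfies both $e$ and $e'$, the endpoints receive $x_{z(u)}$ and $y_{z(u)}$, and these differ with probability $(1-\xi)/2$. An optimal $z$ therefore gives $\cut(f)\ge c_\Theta-2\gamma$.

\emph{Soundness:} Let $f_{v,b}(x)$ be the average of $f$ on the cloud $(v,b,x)$, and put
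\[
g_{u,b}(x)=\E_{e=(u,v)}\big[f_{v,b}(x\circ\pi_e^{-1})\big],\qquad t_u(b)=\E_{x\sim\nu_b^{\otimes L}}[g_{u,b}(x)].
\]
By biregularity $\mean(f)=\E_u\bal(t_u)$, and by construction
\[
\cut(f)=\E_u\E_\Theta\E_{x,y}\Big[\frac{1-g_{u,b}(x)g_{u,b'}(y)}2\Big].
\]
Choose $\eta$ so that \eqref{eq:smooth} is at most $\eps/3$ for every configuration of $\Theta$. Choose $\tau$ so that Theorem~\ref{thm:mossel} holds for each of them with error $\eps/3$. Call $u$ \emph{bad} if $\Inf_i(T_{1-\eta}g_{u,b})>\tau$ for some $i$ and $b$. Any other $u$ contributes at most $\val(t_u)+2\eps/3$, so it suffices to show that at most an $\eps/3$ fraction of $\mathcal U$ is bad.

Label each bad $u$ by such an $i$. By convexity of influences, at least a $\tau/2$ fraction of the edges $e=(u,v)$ at $u$ have $\Inf_{\pi_e(i)}(T_{1-\eta}f_{v,b})\ge\tau/2$. For each $v$, at most $2|B|/(\eta\tau)$ labels have influence at least $\tau/2$ on one of the functions $T_{1-\eta}f_{v,b}$. Label $v$ by a random one of these, and choose all remaining labels arbitrarily. If more than an $\eps/3$ fraction of $\mathcal U$ were bad, this would satisfy at least an $\eps\eta\tau^2/(12|B|)$ fraction of $\mathcal E$ in expectation. That is impossible for small enough $\gamma$.
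\end{proof}

For a blueprint with $B=\{b\}$ and a single configuration $(b,b,\xi)$, concavity turns the soundness into
\begin{equation}\label{eq:single}
\cut(f)\le C_{\rho(b,b,\xi)}\big(\mean(f),\mean(f)\big)+\eps .
\end{equation}
This is the bound of Austrin and Stankovi\'c \cite{AS}.

\subsection{Hardness for Max-Bisection}\label{sec:bis}

The following theorem is the main technical result. It is proved in Section~\ref{sec:sphere}.

\begin{thm}\label{thm:blueprint}
There are a rational $\lambda>0$ and a blueprint with $\beta>0$ and $c_\Theta\ge c-10^{-3}\lambda$ such that every $t\colon B\to[-1,1]$ satisfies
\[
\val(t)+\frac\lambda\beta\,|\bal(t)|\le s+0.74\lambda .
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $q=1/2$]
Apply Theorem~\ref{thm:red} to this blueprint with $\eps=10^{-3}\lambda$, obtaining a graph $G$ on $N$ vertices with $N$ large. Let $G'$ be the disjoint union of $G$ and a star with center $o$ and $\beta N+1$ leaves. Scale the edge weights so that $G$ has total weight $1$ and the star has total weight $2\lambda$, spread evenly.

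\emph{Completeness:} Extend the assignment of Theorem~\ref{thm:red} by giving $o$ the value $1$ and the leaves the value $-1$. The values sum to $\beta N+1-(\beta N+1)=0$, so this is a bisection. It cuts weight at least $c_\Theta-\eps+2\lambda\ge c+1.998\lambda$.

\emph{Soundness:} Let $f$ be an assignment to $G'$ whose values have a sum $S$ with
\begin{equation}\label{eq:near}
|S|+1\le10^{-3}\beta N .
\end{equation}
This includes all bisections. Let $m$ and $a$ be the means of $f$ on $G$ and on the leaves. From $mN+f(o)+(\beta N+1)a=S$ we get $|a|\le|m|/\beta+10^{-3}$. The weight cut in the star is $\lambda(1-f(o)a)\le\lambda(1+|a|)$. Take the random function $t$ of Theorem~\ref{thm:red} for the restriction of $f$ to $G$. Since $|m|\le\E|\bal(t)|$, the total weight cut is at most
\[
\E\Big[\val(t)+\frac\lambda\beta|\bal(t)|\Big]+\eps+1.001\lambda\le s+1.742\lambda .
\]
Finally, $1.742/1.998<0.872<s/c$, and hence
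\[
\frac{s+1.742\lambda}{c+1.998\lambda}<\frac sc=\agw .\qedhere
\]
\end{proof}

\subsection{Hardness for Every Cardinality Constraint}

Other values of $q$ are reached by adding isolated vertices, as in \cite{AS}. Write $r=|1-2q|$.

\begin{claim}\label{cl:pad}
Let $0\le r_1\le r$. To a graph on $n$ vertices one can add $j=\frac{r-r_1}{1-r}n+O(1)$ isolated vertices so that the following holds. Every assignment with sum $r_1n$ extends to one of mean $r$, and every assignment of mean $r$ has sum between $r_1n-O(1)$ and $r_1n+2j$ on the original vertices.
\end{claim}

\begin{proof}
Take the least $j\ge(r-r_1)n/(1-r)$ for which $q(n+j)$ is an integer. The required total is $r(n+j)$. It exceeds $r_1n$ by a number in $[0,j]$, which has the parity of $j$ if $r_1n$ is the sum of an assignment. This gives the extension. The sum on the original vertices differs from $r(n+j)$ by at most $j$, which gives the bounds.
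\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for general $q$]
For small $b$ we have $\rho(b,b,-\kappa)=-\kappa-(1+\kappa)b^2+O(b^4)$. By \eqref{eq:gamma},
\[
C_\rho(m,m)=\frac{\arccos\rho}\pi-\frac12\sqrt{\frac{1-\rho}{1+\rho}}\;m^2+O(m^4)
\]
uniformly for $\rho$ near $-\kappa$. Together these give
\[
C_{\rho(b,b,-\kappa)}(b,b)=s-\Big(\frac12-\frac1\pi\Big)\sqrt{\frac{1+\kappa}{1-\kappa}}\;b^2+O(b^4).
\]
Fix a rational $b$ with $0<b\le10^{-4}\beta$ for which this quantity, call it $s'$, is smaller than $s$. Here $\beta$ is as in Theorem~\ref{thm:blueprint}.

If $r\le b$, apply Claim~\ref{cl:pad} with $r_1=0$ to the graph $G'$ of Section~\ref{sec:bis}, which has at most $2N+2$ vertices. Every feasible assignment has a sum $S$ on $G'$ with $|S|\le8rN+O(1)$. Thus \eqref{eq:near} holds for large $N$, and the gap is unchanged.

If $r>b$, apply Theorem~\ref{thm:red} to the single configuration $(b,b,\xi)$ with rational $\xi$ close to $-\kappa$, and then Claim~\ref{cl:pad} with $r_1=b$. The completeness is arbitrarily close to $c$. Feasible assignments have mean at least $b-O(1/n)$ on the original graph, and $C_\rho(m,m)$ decreases for $m\ge0$. So by \eqref{eq:single} the soundness is at most $s'$ plus an arbitrarily small error.

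Both ratios are below $\agw$ and independent of $q$.
\end{proof}

\subsection{Hardness for Max-$k$-VC and CC-Max-2-Sat}\label{sec:vc}

In this subsection $\alpha=\allz$. We use the following description of this constant, due to Austrin \cite{Aus07} and Brakensiek, Huang and Zwick \cite[Section 3]{BHZ}. There is a number $b\approx0.1625$ such that
\begin{equation}\label{eq:llz}
\Gamma_\rho(p)=1-\alpha,\qquad\text{where }\rho=-\frac{1-b}{1+b}\text{ and }p=\frac{1-\alpha b}2 .
\end{equation}
Put $a=(1-b)/2\approx0.419$ and $\psi(x)=1-\Gamma_\rho(1-x)$. The function $\psi$ is concave, and \eqref{eq:gamma} and \eqref{eq:llz} give $\psi(p)=2a\alpha$ and $\psi(1-p)=\alpha$. Its slopes at these points are $\sigma_1=\psi'(p)\approx1.37$ and $\sigma_2=\psi'(1-p)\approx0.63$.

\begin{thm}\label{thm:vccurve}
Let $q\in(a,1-a)$ be rational, and put
\[
\omega_1=\frac{1-a-q}b,\qquad\omega_2=\frac{q-a}b,\qquad M(q)=\frac{2a\omega_1}{\sigma_1}+\frac{\omega_2}{\sigma_2}.
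\]
For every $\eps>0$, Max-$k$-VC with constraint $q$ is UG-hard to approximate within
\[
\allz+\frac{(1-\allz)(q-1/2)}{M(q)}+\eps .
\]
\end{thm}

\begin{proof}
Choose a rational $\tilde b$ close to $b$ and a rational $\xi$ slightly larger than $-1+2\tilde b$. Apply Theorem~\ref{thm:red} to the single configurations $(-\tilde b,-\tilde b,\xi)$ and $(\tilde b,\tilde b,\xi)$, with the same Unique Games instance, obtaining $G_1$ and $G_2$. We write $o(1)$ for errors that can be made arbitrarily small by these choices. Both configurations have correlation $\rho+o(1)$.

The graphs are regular, so a set of density $x$ with $\pm1$ indicator $f$ covers an $x+\cut(f)/2$ fraction of the edges. In the completeness case, $G_1$ has a set of density $(1-\tilde b)/2$ covering a $2a-o(1)$ fraction, and $G_2$ has a set of density $(1+\tilde b)/2$ covering a $1-o(1)$ fraction. In the soundness case, by \eqref{eq:single} and \eqref{eq:gamma}, a set of density $x$ in either graph covers at most $2x-\Gamma_\rho(x)+o(1)=\psi(x)+o(1)$.

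Take a disjoint union of copies of $G_1$ and $G_2$, in proportions for which the union of the completeness sets has density exactly $q$. The copies of $G_i$ then contain an $\omega_i+o(1)$ fraction of the vertices. Give them total edge weight $\omega_i/\sigma_i+o(1)$. In the completeness case a feasible set covers weight $M(q)-o(1)$.

In the soundness case, let a feasible set have density $x_i$ in the copies of $G_i$, so that $\omega_1x_1+\omega_2x_2=q+o(1)$. Bound $\psi$ by its tangent at $p$ on copies of $G_1$, and by its tangent at $1-p$ on copies of $G_2$. Up to $o(1)$, the weight covered is at most
\[
\frac{\omega_1}{\sigma_1}\big(2a\alpha+\sigma_1(x_1-p)\big)+\frac{\omega_2}{\sigma_2}\big(\alpha+\sigma_2(x_2-1+p)\big)
=\alpha M(q)+q-\omega_1p-\omega_2(1-p).
\]
Since $p-\frac12=\alpha(a-\frac12)$ and $\omega_1a+\omega_2(1-a)=q$, we have $\omega_1p+\omega_2(1-p)=\frac12+\alpha(q-\frac12)$. The bound is therefore $\alpha M(q)+(1-\alpha)(q-\frac12)$.
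\end{proof}

This proves Theorem~\ref{thm:vc} for Max-$k$-VC with $a<q\le1/2$. Adding isolated vertices while keeping $k$ fixed does not change the optimum, so the hardness extends to all smaller $q$ \cite{AS}. Finally, Max-$k$-VC is a special case of CC-Max-$2$-Sat, and negating all literals exchanges the constraints $q$ and $1-q$.

\section{Constructing the Blueprint}\label{sec:sphere}

We now prove Theorem~\ref{thm:blueprint}. Throughout, $d$ is sufficiently large, asymptotic notation refers to $d\to\infty$, and $(u,v)$ is a uniformly random pair of unit vectors in $\mathbb R^d$ with $\ip uv=-\kappa$. For measurable $F\colon S^{d-1}\to[-1,1]$ let
\[
\cut(F)=\E\Big[\frac{1-F(u)F(v)}2\Big],\qquad\|F\|_1=\E|F(u)|.
\]
For a unit vector $n$, the \emph{hemisphere} $H_n(u)=\sgn\ip nu$ has $\cut(H_n)=s$. We call $F$ \emph{planar} if it depends only on $(u_1,u_2)$. We will see that threshold rounding produces only such functions, up to rotation.

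\subsection{Planar Cuts and Hemispheres}

We start with a special case of the rearrangement inequality of Baernstein and Taylor \cite{BT}, which has a short proof.

\begin{lemma}\label{lem:circle}
Let $f,g\colon\mathbb R/2\pi\mathbb Z\to[-1,1]$ be measurable and change sign under translation by $\pi$. Let $K$ be a bounded nondecreasing function on $[-1,1]$. Then
\[
\iint f(\phi)g(\phi')K(\cos(\phi-\phi'))\,d\phi\,d\phi'
\]
is maximized by $f=g=\sgn\cos$.
\end{lemma}

\begin{proof}
The kernel is almost everywhere a constant plus a nonnegative mixture of the indicators $\mathbf 1[\dist(\phi,\phi')\le a]$, $0\le a\le\pi$. The constant contributes zero. Since $g(\phi+\pi)=-g(\phi)$, the function $G(\phi)=\int_{\phi-a}^{\phi+a}g$ is the same for $a$ and $\pi-a$, so we may assume $a\le\pi/2$.

Now $G$ is $2$-Lipschitz, $|G|\le2a$, and $G(\phi+\pi)=-G(\phi)$. It therefore vanishes at two antipodal points $\phi_0$ and $\phi_0+\pi$, and
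\[
\int fG\le\int2\min\big\{a,\dist(\phi,\{\phi_0,\phi_0+\pi\})\big\}\,d\phi .
\]
The right side does not depend on $\phi_0$, and it is attained by $f=g=\sgn\cos$.
\end{proof}

The next lemma is in the spirit of \cite{FS} and of the robust forms of Borell's inequality \cite{MN,Eld}. What we need is that the error is exponentially small although all edges have exactly the same angle. The split into even and odd parts is as in \cite{KKMO}.

\begin{lemma}\label{lem:stab}
Every planar $F$ satisfies $\cut(F)\le s+e^{-\Omega(d)}$. Moreover, either $\|F-H_n\|_1\le d^{-7}$ for some $n$, or $\cut(F)\le s-d^{-85}$.
\end{lemma}

\begin{proof}
Write $F=F_e+F_o$ with $F_e$ even and $F_o$ odd. Both parts are planar and bounded by $1$. Put $v'=-v$, so that $\ip u{v'}=\kappa$. The cross terms vanish by the symmetry $(u,v)\mapsto(-u,-v)$, and so
\begin{equation}\label{eq:split}
\E[F(u)F(v)]=\E[F_e(u)F_e(v')]-\E[F_o(u)F_o(v')].
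\end{equation}

\emph{The even part.} We claim that $P_k(\kappa)\ge-e^{-\Omega(d)}$ uniformly in $k$. Suppose $P_k(\kappa)\ge\frac\kappa2P_{k-1}(\kappa)>0$, as holds for $k=1$. Then \eqref{eq:rec} gives
\[
(k+d-2)P_{k+1}(\kappa)\ge\big((2k+d-2)\kappa-2k/\kappa\big)P_k(\kappa)\ge(k+d-2)\tfrac\kappa2P_k(\kappa),
\]
provided that $4k\le(d-2)\kappa^2$. By induction, $P_k(\kappa)>0$ for $k\le d/10$. For $k>d/10$, \eqref{eq:laplace} gives
\[
|P_k(\kappa)|\le\Pr[|\omega|>1/2]+\big(\kappa^2+\tfrac14(1-\kappa^2)\big)^{k/2}=e^{-\Omega(d)}.
\]
Expanding $F_e$ in spherical harmonics, we conclude that
\begin{equation}\label{eq:even}
\E[F_e(u)F_e(v')]\ge-e^{-\Omega(d)}.
\end{equation}

\emph{The joint density.} Let $x,y\in\mathbb R^2$ be the projections of $u,v'$ to the first two coordinates. Their joint density on $\{|x|,|y|<1\}$ is
\[
K_0(x,y)=Z\Big(\frac{\max\{\Delta,0\}}{1-\kappa^2}\Big)^{(d-5)/2},\qquad
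\Delta=(1-|x|^2)(1-|y|^2)-(\kappa-\ip xy)^2,
\]
for a constant $Z$. To see this, take two independent uniform unit vectors and put $A=(1-|x|^2)(1-|y|^2)$. Their projections have density proportional to $A^{(d-4)/2}$. Their inner product is $\ip xy+\sqrt A\,t$, where $t$ is independent of $x,y$ and has density proportional to $(1-t^2)^{(d-5)/2}$. Conditioning the inner product to equal $\kappa$ gives the formula.

Where $\Delta>0$, it is the determinant of a positive definite matrix obtained from $\left(\begin{smallmatrix}1&\kappa\\\kappa&1\end{smallmatrix}\right)$ by subtracting the Gram matrix of $x,y$. Hence $\Delta\le1-\kappa^2$, and since $K_0$ has integral $1$ we get $Z\ge\pi^{-2}$. In the other direction, if $|x|,|y|\le R\le1/4$ then
\[
\Delta\ge(1-R^2)^2-(\kappa+R^2)^2=(1+\kappa)(1-\kappa-2R^2)\ge(1-\kappa^2)(1-7R^2)>0 .
\]
For fixed $|x|,|y|\le1/4$, the derivative of $K_0$ with respect to $\ip xy$ is
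\[
Z\,\frac{(d-5)(\kappa-\ip xy)}{1-\kappa^2}\Big(\frac\Delta{1-\kappa^2}\Big)^{(d-7)/2}>0 .
\]
Fix $R=4\sqrt{(\ln d)/d}$ from now on. For $|x|,|y|\le R$ this derivative is at least $(1-7R^2)^{d/2}\ge e^{-4dR^2}=d^{-64}$. Therefore, for any fixed radii $|x|,|y|\le1/4$, the kernel
\[
K(x,y)=K_0(x,y)-d^{-64}\ip xy\,\mathbf 1[|x|,|y|\le R]
\]
is a nondecreasing function of the cosine of the angle between $x$ and $y$.

\emph{The odd part.} View planar functions as functions of $x$, and write
\[
\int_{|x|\le R}F_o(x)\,x\,dx=\int_{|x|\le R}F(x)\,x\,dx=m\,n
\]
with $m\ge0$ and $n$ a unit vector in the plane. Let $H=H_n$. The same integral for $H$ is $m_0n$, where $m_0=4R^3/3\ge d^{-2}$. Moreover,
\[
D:=m_0-m=\int_{|x|\le R}|H(x)-F(x)|\,|\ip nx|\,dx\ge0 .
\]
Applying Lemma~\ref{lem:circle} to each pair of radii and integrating gives
\[
\iint_{|x|,|y|\le1/4}F_o(x)F_o(y)K(x,y)\le\iint_{|x|,|y|\le1/4}H(x)H(y)K(x,y).
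\]
By \eqref{eq:tail}, the restriction to $|x|,|y|\le1/4$ omits probability $e^{-\Omega(d)}$. Since $\E[H(u)H(v')]=2s-1$, we obtain
\[
\E[F_o(u)F_o(v')]\le2s-1-d^{-64}(m_0^2-m^2)+e^{-\Omega(d)}.
\]
Combining this with \eqref{eq:split}, \eqref{eq:even} and $m_0^2-m^2\ge m_0D$ yields
\begin{equation}\label{eq:deficit}
\cut(F)\le s-\tfrac12d^{-66}D+e^{-\Omega(d)}.
\end{equation}
This proves the first assertion.

For the second, note that $\Pr[|x|>R]\le2d^{-8}$ by \eqref{eq:tail}, that $\Pr[|\ip nx|<d^{-9}]\le d^{-8}$, and that the density of $x$ is at most $d$. Hence $\|F-H\|_1\le6d^{-8}+d^{10}D$. If $\|F-H\|_1>d^{-7}$, then $D\ge d^{-18}$, and \eqref{eq:deficit} gives $\cut(F)\le s-d^{-85}$.
\end{proof}

\subsection{Reweighting the Edges}

Let $Q(z)=(z^6-12z^4+75z^2+44)/108$. The identity
\[
108\,(Q(z)-z)=(z-1)^2(z-2)^2(z^2+6z+11)
\]
and the evenness of $Q$ show that $Q(z)\ge|z|$ for all real $z$. Also,
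\begin{equation}\label{eq:Qbar}
\bar Q:=\E Q(\sqrt d\,u_1)\longrightarrow\frac{15-36+75+44}{108}=\frac{49}{54}.
\end{equation}

\begin{lemma}\label{lem:weights}
There is a polynomial $h=h(u_1,v_1)$ with $\E h=0$ and $|h|=O(d^6)$ on all edges $(u,v)$, such that for every unit vector $n$,
\[
\E\big[h\cdot\mathbf 1[H_n(u)\ne H_n(v)]\big]=Q(\sqrt d\,n_1)-\bar Q .
\]
\end{lemma}

\begin{proof}
The vectors $w=(u+v)/|u+v|$ and $w'=(u-v)/|u-v|$ form a uniformly random orthonormal pair. For $e\in\mathbb R^d$ put $\zeta(e)=\ip ew+i\ip e{w'}$. For a fixed unit vector $e$ we have $|\zeta(e)|\le1$ and $\E|\zeta(e)|^2=2/d$, and the argument of $\zeta(e)$ is uniform and independent of its modulus.

Fix $n$ and $k\in\{2,4,6\}$, and consider
\[
I_k(e)=\E\big[\operatorname{Re}(\zeta(e)^k)\cdot\mathbf 1[H_n(u)\ne H_n(v)]\big].
\]
This is an average of homogeneous harmonic polynomials of degree $k$ in $e$, and it is invariant under orthogonal maps fixing $n$. Thus $I_k(e)=I_k(n)P_k(\ip en)$ on the unit sphere.

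If $\zeta(n)$ has argument $\phi$, then $\ip nu=|\zeta(n)|\cos(\phi-\theta/2)$ and $\ip nv=|\zeta(n)|\cos(\phi+\theta/2)$. These have opposite signs exactly when $\phi$ is within $\theta/2$ of $\pm\pi/2$. Therefore
\[
J_k:=I_k(n)=\E|\zeta(n)|^k\cdot\frac1\pi\int_{(\pi-\theta)/2}^{(\pi+\theta)/2}\cos k\phi\,d\phi
=(-1)^{k/2}\,\frac{2\sin(k\theta/2)}{\pi k}\,\E|\zeta(n)|^k ,
\]
which does not depend on $n$. Since $2\pi/3<\theta<\pi$, none of $\sin\theta$, $\sin2\theta$, $\sin3\theta$ vanishes. Jensen's inequality gives $\E|\zeta(n)|^k\ge(2/d)^{k/2}$, so $|J_k|=\Omega(d^{-3})$.

Now expand $Q(\sqrt d\,t)-\bar Q=\sum_{k\in\{2,4,6\}}a_kP_k(t)$. There is no $P_0$ term, by the definition of $\bar Q$. The left side has coefficients $O(d^3)$, and by \eqref{eq:rec} each $P_k(t)$ tends to $t^k$ coefficientwise. Hence $a_k=O(d^3)$. With $e_1$ the first standard basis vector, set
\[
h=\sum_{k\in\{2,4,6\}}\frac{a_k}{J_k}\operatorname{Re}(\zeta(e_1)^k),\qquad
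\zeta(e_1)=\frac{u_1+v_1}{\sqrt{2-2\kappa}}+i\,\frac{u_1-v_1}{\sqrt{2+2\kappa}} .
\]
Then $|h|=O(d^6)$, and $\E h=0$ because the argument of $\zeta(e_1)$ is uniform. The required expectation equals $\sum_ka_kP_k(n_1)=Q(\sqrt d\,n_1)-\bar Q$.
\end{proof}

Let $\lambda=d^{-100}$. We weight the edges by $W=1-0.8\lambda h$ and the vertices by $1+u_1$. Both weights are nonnegative and have mean $1$. Define
\[
\val(F)=\E\Big[W\cdot\frac{1-F(u)F(v)}2\Big],\qquad\bal(F)=\E[(1+u_1)F(u)].
\]

\begin{lemma}\label{lem:lagrange}
Every planar $F$ satisfies $\val(F)+\lambda d\,|\bal(F)|\le s+0.73\lambda$.
\end{lemma}

\begin{proof}
If $\cut(F)\le s-d^{-85}$, the left side is at most $s-d^{-85}+O(\lambda d^6)<s$.

Otherwise, Lemma~\ref{lem:stab} gives an $n$ with $\|F-H_n\|_1\le d^{-7}$. Put $z=\sqrt d\,n_1$. Replacing $F$ by $H_n$ changes $\E[h\cdot(1-F(u)F(v))/2]$ by $O(d^6\cdot d^{-7})=o(1)$. The first assertion of Lemma~\ref{lem:stab} and Lemma~\ref{lem:weights} thus give
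\[
\val(F)\le s+e^{-\Omega(d)}-0.8\lambda\big(Q(z)-\bar Q\big)+o(\lambda).
\]
Next, $\E[u\sgn\ip nu]=n\E|u_1|$ by symmetry, so $\bal(H_n)=n_1\E|u_1|$. As $\sqrt d\,\E|u_1|\to\sqrt{2/\pi}<0.8$, we get
\[
d\,|\bal(F)|\le0.8|z|+2d^{-6}\le0.8\,Q(z)+o(1).
\]
Hence $\val(F)+\lambda d\,|\bal(F)|\le s+(0.8\,\bar Q+o(1))\lambda$. The lemma follows from \eqref{eq:Qbar}, since $0.8\cdot49/54<0.726$.
\end{proof}

\subsection{From the Sphere to a Finite Blueprint}

\begin{proof}[Proof of Theorem~\ref{thm:blueprint}]
Let $t\colon[-1,1]\to[-1,1]$ be measurable, and write $\bar u=(u_2,\dots,u_d)$. For a standard Gaussian vector $g\in\mathbb R^{d-1}$, define
\[
F_g(u)=\sgn\Big(\Phi^{-1}\Big(\frac{1+t(u_1)}2\Big)\sqrt{1-u_1^2}+\ip g{\bar u}\Big),
\]
where $\Phi^{-1}$ may take the values $\pm\infty$. For each fixed $g$, a rotation fixing $e_1$ makes $F_g$ planar. This rotation preserves $\val$ and $\bal$, since the weights depend only on first coordinates. So Lemma~\ref{lem:lagrange} applies to every $F_g$.

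For fixed $u$ and $v$, the variables $\ip g{\bar u}/|\bar u|$ and $\ip g{\bar v}/|\bar v|$ are standard normal, with correlation given by the formula $\rho(u_1,v_1,-\kappa)$. In particular $\E_gF_g(u)=t(u_1)$. Averaging Lemma~\ref{lem:lagrange} over $g$ and using convexity of the absolute value gives
\begin{equation}\label{eq:cont}
\E\big[W\,C_{\rho(u_1,v_1,-\kappa)}(t(u_1),t(v_1))\big]+\lambda d\,\big|\E[(1+u_1)t(u_1)]\big|\le s+0.73\lambda .
\end{equation}

Let $I=[-1/8,1/8]$. Let $\Theta$ be the law of $(u_1,v_1,-\kappa)$ weighted by $W$ and conditioned on $u_1,v_1\in I$. Let $\mu$ be the law of $u_1$ weighted by $1+u_1$ and conditioned on $u_1\in I$. Each conditioning discards mass $e^{-\Omega(d)}$. Thus $c_\Theta=c$, and $\beta=\E[(1+u_1)u_1]\pm e^{-\Omega(d)}=1/d\pm e^{-\Omega(d)}$. Extending a measurable $t\colon I\to[-1,1]$ by zero, we deduce from \eqref{eq:cont} that
\[
\val(t)+\frac\lambda\beta|\bal(t)|\le s+0.73\lambda+e^{-\Omega(d)}\le s+0.735\lambda .
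\]
Fix $d$ large enough for this and all earlier estimates.

It remains to discretize. Partition $I$ into short intervals, and replace each bias by a rational point of its interval. Replace $-\kappa$ by a nearby rational $\xi\in(-0.7,-0.68)$, and the probabilities by nearby positive rationals. All the resulting triples are configurations, since $1-1/4-0.7>0$ and $\xi<-1/64\le bb'$. A function on the new set $B$ corresponds to a step function on $I$. Since $C_\rho(m,m')$ is uniformly continuous, the changes in $\val(t)$, $\bal(t)$, $\beta$ and $c_\Theta$ can be made arbitrarily small, uniformly in $t$. A sufficiently fine discretization therefore has all the stated properties.
\end{proof}

\section{Conclusion and Some Open Questions}\label{sec:concl}

Under the UGC, every cardinality constraint makes Max-Cut strictly harder to approximate, and every one except bisection does the same to Max-$2$-Sat. The threshold of Max-Bisection lies between $0.8776$ and $\agw-\delta$, and finding it remains open. A numerical search for blueprints satisfying an inequality like that of Theorem~\ref{thm:blueprint} may give a much larger $\delta$. It would be interesting to know whether the ratio $0.87853$ of \cite{BHPZ} can be turned into hardness.

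The star makes our instances far from regular, and we do not know whether Max-Bisection on regular graphs is approximable within $\agw-\eps$. For Max-$k$-VC we ask whether the construction of Theorem~\ref{thm:vccurve}, with the two biases optimized separately for each $q$, gives the exact threshold for all $q$.

\end{document}
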